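\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,a4wide}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dep}{dp}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BW}{\mathbb{W}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
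\newcommand{\CG}{\mathcal{G}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\Fo}{\mathfrak{o}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\let\le\leqslant
\let\ge\geqslant
\let\phi\varphi
\let\epsilon\varepsilon

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newenvironment{Proof}{\noindent{\bf Proof.}\ }{\hfill$\square$\par\medskip}
\newcommand{\Step}[1]{\par\medskip\noindent\emph{#1}\ }

\begin{document}

\title{Curves with Many Automorphisms\\ and Complex Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, with finitely many exceptions, the jacobian of a complex curve with many automorphisms has complex multiplication if and only if the curve is dominated by a Fermat curve.
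\end{abstract}

{\renewcommand{\thefootnote}{}
\footnotetext{MSC classification: 14H37 (11G32, 14H30, 14K22)}}

\section{Introduction}

Consider a smooth connected projective complex curve $X$ of genus at least $2$. One says that $X$ has \emph{many automorphisms} if the pair $(X,\Aut(X))$ is rigid. By Wolfart \cite{Wolfart1997} this happens exactly when $X$ is a Galois cover of $\BP^1$ with three branch points. An abelian variety $A$ has \emph{complex multiplication}, or CM, if $\End(A)\otimes\BQ$ contains an \'etale algebra of degree $2\dim A$.

Oort \cite[Question 5.18.(1)]{Oort} asked whether the jacobian of a curve with many automorphisms has CM. This is true if the curve is \emph{dominated by a Fermat curve}, that is, if it receives a non-constant morphism from some curve $x^n+y^n=z^n$. It is false in general, as Wolfart \cite{Wolfart2000} found. The problem then became to determine the curves for which the answer is positive.

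Streit \cite{Streit} gave a sufficient condition in terms of characters. M\"uller and Pink \cite{MP} solved the problem for hyperelliptic curves, and Obus and Shaska \cite{OS} for superelliptic curves. In both cases the curves with CM are Fermat quotients, apart from a finite list. Particular families of groups were studied by Carocca, Lange and Rodr\'{\i}guez \cite{CLR}, Reyes-Carocca \cite{RC}, Yang \cite{Yang} and, in the case of Heisenberg groups, Noulas \cite{Noulas}. We show that the pattern of \cite{MP} and \cite{OS} holds with no restriction on the curve or on its group.

\begin{Thm}\label{Main}
For all but finitely many isomorphism classes of curves $X$ with many automorphisms, the following are equivalent:
\begin{enumerate}
\item[(a)] The jacobian of $X$ has complex multiplication.
\item[(b)] The curve $X$ is dominated by a Fermat curve.
\end{enumerate}
Moreover, for all but finitely many of those satisfying (a), the group $\Aut(X)$ is solvable and has an abelian subgroup of index at most $12$.
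\end{Thm}

The exceptional set is finite over all genera together, so this answers Oort's question in every sufficiently large genus. It also shows that only finitely many non-abelian CM fields arise from simple factors of these CM jacobians. The proof gives no explicit bound for the exceptions, and it uses the classification of finite simple groups.

\medskip
The implication (b)$\Rightarrow$(a) is classical. For the converse we derive three necessary conditions for a three-point cover with group $G$ to have CM.

The first concerns the primes $r$ dividing $|G|$. For a CM jacobian the Hodge--Tate projectors at two complex conjugate places add up to the identity. We bound their denominators and let them act on the class of $\Pic^1(X)$ in $H^1(G,\Jac(X))$. This bounds the Sylow subgroups of $G$: see Theorem \ref{HT}. The second condition expresses the potentially good reduction of the jacobian in terms of subgroups of $G$. Potentially good reduction was already used in \cite{OS}, and the picture behind our version is that of Raynaud \cite{Raynaud}. The third condition is a bilinear relation between holomorphic differentials modulo a prime $p$ not dividing $|G|$. It is in the spirit of the obstruction of Dwork and Ogus \cite{DO} for canonical lifts, but does not need ordinary reduction.

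In Sections \ref{Phase} and \ref{Abelian} the third condition settles the groups with an abelian subgroup of bounded index. In Sections \ref{Simple} to \ref{Fitting} we go through the chief factors of $G$ and show that such a subgroup always exists.

\section{Covers and CM projectors}

By a \emph{cover} we mean a connected Galois cover $t\colon X\to\BP^1$ over $\bar\BQ\subset\BC$, of any genus, which is unramified outside $0,1,\infty$. The points above $0,1,\infty$ are its \emph{cusps}. We write $G$ for its group, $\gamma_0,\gamma_1,\gamma_\infty$ for inertia generators with product $1$, and $e$ for the least common multiple of their orders. Any two of the $\gamma_b$ generate $G$. We call $X$ a \emph{CM cover} if $\Jac(X)$ has CM. This property passes to Galois conjugates and to quotients by normal subgroups.

Let $r$ be a prime, let $\Fo\subset\BC_r$ be the valuation ring, with $v(r)=1$, and put $\BW:=W(\bar\BF_r)\subset\Fo$. An embedding $\iota\colon\bar\BQ\to\BC_r$ gives a cover $X_\iota$ over $\BC_r$. If $r\nmid|G|$, this cover has a model over $\BW$ with good, tamely ramified reduction, by Grothendieck and Beckmann \cite{Beckmann}. All endomorphisms of its jacobian are then defined over $\BW$.

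For a CM cover let $Z$ be the center of $\End(\Jac(X))\otimes\BQ$. The characters $\tau\colon Z\to\bar\BQ$ occurring in $H^1(X,\CO_X)$ form a CM type of $Z$, and the Galois conjugates of this type separate the characters of $Z$. Let $\pi_\iota\in Z\otimes\BC_r$ be the idempotent which has the value $1$ exactly at these $\iota\tau$. With complex conjugation $c$ we have
\begin{equation}\label{Conj}
\pi_\iota+\pi_{\iota c}=1,
\end{equation}
and the $\pi_\iota$ generate the algebra $Z\otimes\BC_r$.

\section{A Hodge--Tate inequality}

The \emph{depth} $\dep(P)$ of a finite $r$-group $P$ is the infimum of all $a\ge0$ with the following property: over any complete algebraically closed extension of $\BQ_r$, every \'etale $P$-torsor on the disc $|x|\le1$ is trivial on $|x|\le|r|^a$. Depth does not increase on passing to subgroups, and it is subadditive in extensions.

\begin{Prop}\label{Depth}
\begin{enumerate}
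\item[(a)] If $P$ is abelian of exponent $r^n$, then $\dep(P)\le n+\frac1{r-1}$.
\item[(b)] If $r$ is odd and $P$ has exponent $r$ and class $2$, then $\dep(P)\le\frac32\cdot\frac r{r-1}$.
\end{enumerate}
\end{Prop}

\begin{Proof}
In (a) the torsor is given by $r^n$-th roots of units $f$ with $f(0)=1$. These satisfy $|f(x)-1|\le|x|$, so the binomial series gives the claim.

For (b) fix a rational $a>\frac r{r-1}$. Let $L(b)$ be the Lie algebra of the largest quotient of exponent $r$ and class $2$ of the fundamental group of $|x|\le|r|^b$. The involution $x\mapsto-x$ splits it as $L(b)^+\oplus L(b)^-$. By (a) the image of $L(b+a)$ lies in $[L(b),L(b)]$. So does the image of $L(b+\frac a2)^+$, because an invariant character is given by an even unit, which satisfies $|f(x)-1|\le|x|^2$.

Hence $L(\frac{3a}2)^+$ maps into $[L(a),L(a)]$, and $L(\frac{3a}2)^-$ maps into $[L(\frac a2)^+,L(\frac a2)^-]$. Both of these map to zero in $L(0)$.
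\end{Proof}

The \emph{inertia group} of a type $2$ point of the Berkovich curve $X_\iota^{\rm an}$ is the group of elements of $G$ which fix the point and act trivially on its residue curve. It is an $r$-group. Let $\dep_r(X)$ be the largest depth of these groups, for all points and all $\iota$.

\begin{Thm}\label{HT}
For any CM cover and any prime $r$ there exists $\varpi\in\Fo$ with $v(\varpi)\le\dep_r(X)+\frac3{r-1}$ such that:
\begin{enumerate}
\item[(a)] $\varpi\pi_\iota\in\End(\Jac(X))\otimes\Fo$ for all $\iota$.
\item[(b)] $v(|G|)\ \le\ v(\varpi)+v(e)+v\bigl(\exp H^2(G,\BC^\times)\bigr)$.
\end{enumerate}
\end{Thm}

\begin{Proof}
Put $a:=\dep_r(X)$. In the first three steps we fix $\iota$ and omit it from the notation.

\Step{Step 1: Splitting over discs.}
For $t_0\ne0,1$ put $d(t_0):=\min(|t_0|,|1-t_0|)$. We claim that the cover splits over $|t-t_0|<|r|^ad(t_0)$.

Take a radius $\rho<d(t_0)$ in $|\BC_r^\times|$ and a generic point $t_1$ of the disc $|t-t_0|\le\rho$ in a larger field. The preimage of $|t-t_1|<\rho$ is a union of residue discs, and the stabilizer of each is an inertia group. So the cover splits over $|t-t_1|<|r|^a\rho$. By Dwork's transfer theorem \cite[Thm.\;9.6.1]{Kedlaya}, the horizontal sections at the center of a differential module on a closed disc converge up to the generic radius of convergence. Apply this to $t_*\CO_X$ and let $\rho$ tend to $d(t_0)$.

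\Step{Step 2: A lattice of differentials.}
Let $x$ run through $t$, $1-t$, $1/t$. The three affinoids $\{|x|\le1,\ |1-x|=1\}$ cover $\BP^1$. For small $\epsilon$ the preimage of $|x|\le\epsilon$ is a union of closed discs, each with a coordinate $z$ such that $|z|\le1$ and $x=\beta z^n$ for a constant $\beta$. Let $\CX$ be the minimal semistable formal model of $X$ whose vertices include the boundary points of these discs and the points above the Gauss point.

Define a $G$-equivariant line bundle $\CL$ on $\CX$, with generic fiber $\Omega_X$, by taking the generator $n\,dz$ on these discs and $d\log x$ over $\{\epsilon\le|x|\le1,\ |1-x|=1\}$. We claim that at each vertex a generator of $\CL$ has norm at least $|r|^a$ relative to the dualizing sheaf $\omega_\CX$.

Take a general residue disc at the vertex, with coordinate $z$ and with center above a point $t_0$. By minimality no vertex lies in a sheet over the disc of Step 1. So the sheet through $z=0$ lies inside the residue disc. The Schwarz lemma gives $|dt/dz|\ge|r|^ad(t_0)$ at $z=0$. As $|d\log x|=|dt|/d(t_0)$, the claim follows.

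\Step{Step 3: An integral Hodge--Tate decomposition.}
All these data are defined over a finite extension $K$ of $\BQ_r$. Let $\nu$ be the projection from the pro-\'etale site of $X$ over $\BC_r$ to $\CX$. We use three known facts.

First, $R\Gamma(X,\BZ_r)\otimes\Fo\to R\Gamma(X,\hO^+)$ is an almost isomorphism \cite[Thm.\;5.1]{Scholze}.

Second, there is the Faltings extension $0\to\hO(1)\to\CE\to\hO\otimes\Omega_X\to0$ with $\CE={\rm gr}^1\CO\mathbb{B}_{\rm dR}^+$. Its boundary map identifies $\Omega_X$ with $R^1\nu_*\hO(1)$ \cite[\S6]{Scholze}. Let $\CI\subset\hO(1)$ be the image of $\ker(\theta\colon\mathbb{A}_{\rm inf}\to\hO^+)$. It equals $(\zeta_r-1)^{-1}\hO^+(1)$, and so is isomorphic to $\hO^+$.

Third, $\nu_*\hO^+=\CO_\CX$, the sheaves $R^i\nu_*\hO^+$ are almost zero for $i\ge2$, the torsion of $R^1\nu_*\CI$ is killed by $\zeta_r-1$, and its torsion free quotient is $(\zeta_r-1)^{-1}\omega_\CX$. For this see \cite[\S3 and Thm.\;4.11]{CK}.

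For a local section $f$ of $\CO^+$ over $K$, with a lift $\tilde f\in\mathbb{A}_{\rm inf}$, the element $Df:=f\otimes1-1\otimes\tilde f$ is well defined in $\CE/\CI$. The map $D$ is a derivation lifting $d$. If $f$ is a unit of $\CO$, take for $\tilde f$ the Teichm\"uller lift of a system of $r$-power roots and divide by $f$. This gives $D\log f\in\CE/\CI$, which is additive in products and satisfies $fD\log f=Df$. By additivity it extends to all units. Now define
$$\CL\longrightarrow\nu_*(\CE/\CI),\qquad d\log x\mapsto D\log x,\qquad n\,dz\mapsto n\,Dz+zD\log\beta.$$
These formulas agree on the overlaps. On $|z|=1$ this follows from $x=\beta z^n$. On $|t|=|1-t|=1$ it follows from $Dt+D(1-t)=0$; here we use that there are only three branch points. The map is equivariant under $G$ and under $\Gal(\bar K/K)$.

Composing with the boundary map $\CE/\CI\to\CI[1]$ gives a morphism
$$\CO_\CX\oplus\CL[-1]\longrightarrow R\nu_*\hO^+$$
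in the derived category of $G$-equivariant sheaves of $\Fo$-modules. Its cone is almost isomorphic to the single sheaf $R^1\nu_*\CI/\CL$ in degree $1$. By Step 2 this sheaf is killed by all elements of valuation $>a+\frac2{r-1}$.

Choose $\varpi$ with $a+\frac2{r-1}<v(\varpi)\le a+\frac3{r-1}$, and put $\CK:=R\Gamma(X(\BC),\BZ)\otimes\Fo$. We obtain morphisms
$$\CK\longrightarrow R\Gamma(\CX,\CO_\CX)\oplus R\Gamma(\CX,\CL)[-1]\longrightarrow\CK$$
in $D(\Fo[G])$ whose composite is $\varpi$. Inserting the projector onto the first summand gives an endomorphism $\Theta_\iota$ of $\CK$, which acts on $H^0$ as $\varpi$. On $H^1\otimes\BC_r$ the two summands give a Galois stable decomposition with first term $H^1(X,\CO_X)$. By Tate's theorem this is the Hodge--Tate decomposition, which is compatible with $Z$. Hence $\Theta_\iota$ acts on $H^1$ as $\varpi\pi_\iota$. Since $\End(\Jac(X))$ is saturated in $\End(H^1(X(\BC),\BZ))$, this proves (a).

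\Step{Step 4: The class of $\Pic^1$.}
The truncation $\tau^{\le1}R\Gamma(X(\BC),\BZ)$ defines a class
$$\kappa\in\Ext^2_{\BZ[G]}(H^1,\BZ)=H^2(G,H_1(X(\BC),\BZ))=H^1(G,\Jac(X)(\BC)).$$
The equivariant map $X\to\Pic^1(X)$ is an isomorphism on $H^0$ and $H^1$. So $\pm\kappa$ is the class of the torsor $\Pic^1(X)$, and its order $m$ is the least positive degree of a $G$-invariant divisor class.

The class $\kappa$ is compatible with every endomorphism of $\CK$. Thus $\varpi\kappa=\kappa\circ(\varpi\pi_\iota)$ for all $\iota$. Adding these equations for $\iota$ and $\iota c$ and using \eqref{Conj}, we get $2\varpi\kappa=\varpi\kappa$. Therefore $v(m)\le v(\varpi)$.

Finally put $n:=\exp H^2(G,\BC^\times)$. The $n$-th power of an invariant line bundle can be linearized, so by Hilbert 90 it comes from an invariant divisor. The length of every orbit is divisible by $|G|/e$. Hence $|G|$ divides $mne$, which proves (b).
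\end{Proof}

For a finite $r$-group $P$ let $\len(P)$ be the least length of a normal series with elementary abelian factors.

\begin{Cor}\label{Crude}
Let $X$ be a CM cover.
\begin{enumerate}
\item[(a)] A Sylow $r$-subgroup $P$ of $G$ satisfies $v(|P|)\le5\len(P)+3$.
\item[(b)] If $r\ge5$ and $r\nmid|G|$, then all $\pi_\iota$ lie in $\End(\Jac(X))\otimes\BW$, and $Z$ is unramified at $r$.
\end{enumerate}
\end{Cor}

\begin{Proof}
We have $\dep(P)\le2\len(P)$ and $v(e)\le\len(P)$. By the Hochschild--Serre spectral sequence, an extension by an elementary abelian group multiplies the exponent of the Schur multiplier by at most $r^2$. This gives (a).

In (b) the Hodge filtration is defined over $\BW$, so $\pi_\iota\in Z\otimes\BW[1/r]$. As $v(\varpi)<1$, it is integral. As the $\pi_\iota$ generate $Z\otimes\BC_r$, the algebra $Z\otimes\BW[1/r]$ is split.
\end{Proof}

\section{Stable reduction}

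\begin{Prop}\label{Tree}
Let $X$ be a CM cover such that $G$ has no non-trivial normal $r$-subgroup, and fix $\iota$. Then there exist a subgroup $I<G$ with a normal Sylow $r$-subgroup $Q$ and cyclic quotient $I/Q$, a subset $\Sigma\subset\{0,1,\infty\}$, and conjugates $\gamma_b'\in I$ of $\gamma_b$ for $b\in\Sigma$, such that:
\begin{enumerate}
\item[(a)] If $r$ divides the order of $\gamma_b$, then $b\in\Sigma$.
\item[(b)] The inertia group of every type $2$ point of $X_\iota^{\rm an}$ is conjugate to a subgroup of $Q$.
\item[(c)] In every quotient of $I$ of order divisible by $r$, at least two of the $\gamma'_b$ are non-trivial.
\item[(d)] If $r$ is odd, then in every quotient of $I$ of order $2$ an odd number of the $\gamma'_b$ are non-trivial.
\end{enumerate}
Moreover, if $N$ is normal in $G$ and $X/N$ has genus $0$, then $G/N$ embeds into $\PGL_2(\bar\BF_r)$.
\end{Prop}

\begin{Proof}
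The jacobian has potentially good reduction \cite{ST}, so $X_\iota^{\rm an}$ is a tree. Hence $G$ fixes a type $2$ point $x$. Its inertia group is a normal $r$-subgroup, so $G$ acts faithfully on the residue curve $\bar X$, with quotient $\BP^1$. The last assertion follows from the action on $\bar X/N$.

In a tree the components $U$ of the complement of $x$ correspond bijectively to the points of $\bar X$. Each $U$ is a Galois cover of an open disc, whose group is the stabilizer of the corresponding point. Consider a quotient of this cover, with group $\bar I$. Let $d_\eta$ be the degree of its different and $d_s$ the exponent of the different at the corresponding point of the residue curve. By Kato's local Riemann--Hurwitz formula \cite[\S5]{Kato}, the difference $d_\eta-d_s$ is twice the $\delta$-invariant of a unibranch singularity. So it is even and non-negative.

If $r$ divides $|\bar I|$, then $d_s\ge|\bar I|$. One branch point contributes less than $|\bar I|$ to $d_\eta$, so there are at least two. If $r$ is odd and $|\bar I|=2$, then $d_s=1$, so the number of branch points is odd.

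In particular at most one disc has a group of order divisible by $r$. Let $I$ be this group and $\Sigma$ the set of points $0,1,\infty$ in this disc. If there is no such disc, take $I=1$ and $\Sigma=\emptyset$. We have shown (c) and (d). Assertions (a) and (b) hold because the stabilizer of a point of $U$ preserves $U$.
\end{Proof}

\section{A relation modulo $p$}

Let $X$ be a CM cover, let $p\ge5$ be a prime not dividing $|G|$, and let $Y=X/A$ for an abelian subgroup $A<G$. We fix a place above $p$ and work with the reductions over $k=\bar\BF_p$ and their models over $\BW=W(k)$.

Choose a lift $\phi$ of Frobenius at the generic point of $Y$. At each closed point $y$ take the lift $\phi_y\colon z\mapsto z^p$ for a local parameter $z$ over $\BW$, chosen to cut out the cusp if $y$ is a cusp. For a local differential put
$$\xi_y(w\,dx):=w^p\cdot\frac{\phi(x)-\phi_y(x)}p \bmod p.$$
This is the cocycle of Deligne and Illusie \cite{DI}. For holomorphic $\omega$ the family $(\xi_y(\omega))_y$ represents the image in $H^1(Y,\CO_Y)$ of the divided Frobenius of $\omega$.

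Let $\CC$ denote the Cartier operator. Let $\Delta$ be a divisor of degree $0$ on $Y$ with real coefficients, integral outside the cusps. We call $\Delta$ \emph{admissible} if
\begin{equation}\label{Adm}
\sum_y\Res_y\ \xi_y(\CC\omega)\,\eta=0\qquad\text{whenever}\quad\dv\omega\ge-\lceil p\Delta\rceil\ \text{ and }\ \dv\eta\ge\lfloor p\Delta\rfloor.
\end{equation}
The pluridifferential $(\CC\omega)^p\eta$ has poles only at the cusps, of order at most $p$. So the sum does not depend on the choice of lifts.

Admissibility depends only on the linear equivalence class of $\Delta$. By the semicontinuity of rounding, $\Delta$ is admissible as soon as some sufficiently small perturbation of its coefficients is. Since $(\CC(w\,dx))^p=-\partial_x^{p-1}(w)(dx)^p$, the admissibility of $\Delta+M$ is a Zariski closed condition on $M\in\Jac(Y)$, wherever the two spaces of differentials have constant dimension.

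An \emph{eigenfunction} is a non-zero function $g$ on $X$ on which $A$ acts by a character. We view $\dv g$ as a divisor on $Y$ with rational coefficients. Its coefficients modulo $\BZ$ are the \emph{exponents} of the character.

\begin{Prop}\label{Relation}
The divisor of every eigenfunction is admissible.
\end{Prop}

\begin{Proof}
By Corollary \ref{Crude}\,(b), the element $\pi:=1-\pi_\iota$ is a projector of $H^1_{\rm dR}(X/\BW)$ onto the holomorphic differentials. Let $\phi_1$ be the crystalline Frobenius composed with $p^{-1}\pi+1-\pi$. This is a semilinear automorphism commuting with $Z$. Hence $\pi':=\phi_1\pi\phi_1^{-1}$ is integral and lies in $Z\otimes\BW[1/p]$, so it commutes with $\pi$.

Modulo $p$ the Cartier operator is $\pi\phi_1^{-1}$. For holomorphic $\omega$ the class $\phi_1(\CC\omega)=\pi'\omega$ is therefore holomorphic. By Serre duality the sum in \eqref{Adm}, formed on $X$, vanishes for all holomorphic $\omega$ and $\eta$ on $X$.

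Now take $\omega,\eta$ on $Y$ as in \eqref{Adm}, with $\Delta=\dv g$. Then $g^p\omega$ and $g^{-p}\eta$ are holomorphic on $X$, and $\xi(\CC(g^p\omega))\,g^{-p}\eta=\xi(\CC\omega)\,\eta$. The lifts $\phi$ and $\phi_y$ extend to $X$. So the sum on $X$ is $|A|$ times the sum on $Y$.
\end{Proof}

\begin{Prop}\label{Line}
Suppose that $Y\cong\BP^1$. Consider a character of $A$ whose non-zero exponents are $\Delta_b\in(0,1)$ at the points $b$. If the sums of fractional parts $h:=\sum\{-p\Delta_b\}$ and $h':=\sum\{p\Delta_b\}$ are both at least $p+2$, then $j_b:=\lfloor p\Delta_b\rfloor$ has the same value for all but $2p(p+1)$ of these points.
\end{Prop}

\begin{Proof}
Choose a coordinate $x$ over $\BW$ which is integral at all cusps, and take $\phi(x)=x^p$ and $z=x-b$. Then $\lambda_b:=\xi_b(dx)$ is a polynomial with $\lambda_b'(b)=b^{p-1}$. Put $\Pi:=\prod(x-b)$, of degree $n=h+h'$, and $f:=\prod(x-b)^{j_b}$. For polynomials $S,T$ put
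$$R_i(S,T):=\sum_b\Res_b\ \lambda_b\,fT\,\partial_x^i\Bigl(\frac S{f\Pi}\Bigr)dx.$$
Proposition \ref{Relation} says that $R_{p-1}(S,T)=0$ for $\deg S\le h-2$ and $\deg T\le h'-2$. We have $R_i(xS,T)-R_i(S,xT)=iR_{i-1}(S,T)$. So $R_0$ and $R_1$ vanish for $\deg S\le h-2-p$ and $\deg T\le h'-2-p$.

The products $ST$ span the polynomials of degree $\le n-4-2p$. If a function $a$ on the points $b$ satisfies $\sum a(b)S(b)T(b)/\Pi'(b)=0$ for all of them, then $a$ is given by a polynomial of degree $\le2p+2$.

From $R_0=0$ we thus get $\lambda_b(b)=E(b)$ for such a polynomial $E$. By the residue theorem we may replace $\lambda_b$ by $\lambda_b-E$ in $R_1$. Then $R_1=0$ gives
$$(1+j_b)\bigl(b^{p-1}-E'(b)\bigr)=E_1(b)$$
for another such polynomial $E_1$. Since $x^{p-1}$ is not a derivative, the polynomial $(1+j)(x^{p-1}-E')-E_1$ vanishes identically for at most one $j\in\BF_p$. For every other $j$ it has at most $2p+2$ roots.
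\end{Proof}

An interval of length $1/p\le1/5$ cannot contain almost all of an equidistributed family. So we obtain:

\begin{Cor}\label{Equi}
There is no sequence of data $(X,A,p,\chi)$ as above, with $X/A\cong\BP^1$, together with sets of $m$ cusps of $X/A$, such that $m/p^2\to\infty$ and the exponents of both $\chi$ and $\chi^p$ at these cusps become equidistributed in $\BR/\BZ$.
\end{Cor}

\section{Stationary phase}\label{Phase}

Letting $p$ tend to infinity will turn \eqref{Adm} into a relation in characteristic zero. Here we analyze that relation, using formal microlocalization and the higher residue pairing of K.~Saito.

Let $k$ be algebraically closed of characteristic $0$. Let $\alpha\neq0$ be a differential with at most simple poles on a curve $Y$ over $k$, and define a derivation by $dw=\partial(w)\alpha$. The pair $(Y,\alpha)$ is \emph{of general type} if $\alpha$ is not the pullback of an invariant differential on a one-dimensional algebraic group. It is \emph{new} if $\alpha$ is not a pullback under a morphism of degree $>1$. We need the following theorem of Noordman, van der Put and Top \cite[Thm.\;2.1 and \S3]{NPT}, which extends work of Rosenlicht and of Hrushovski and Itai.

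\begin{Thm}\label{Indep}
Every pair of general type is the pullback of a new pair of general type. For a new pair of general type, distinct differential $k$-embeddings of its function field into a differential field have algebraically independent images.
\end{Thm}

Fix a morphism $Y\to Y'$ such that $\alpha$ is the pullback of $\alpha'$, where either $(Y',\alpha')$ is new of general type, or $\alpha'$ is an invariant differential on $\BG_m\subset Y'$ or on an elliptic curve $Y'$. We call the second alternative the \emph{group case}.

Let $g$ be a root of an element of $k(Y)^\times$, and put $V:=gk(Y)$ and $V':=g^{-1}k(Y)$. If $\alpha$ has no poles, assume that $V\ne k(Y)$. Let $s$ be the pullback of a real divisor $s'$ of degree $0$ supported at the poles of $\alpha'$. Put
\begin{align*}
F&:=\{w\in V\mid\ord_y(w\alpha)+s_y>-1\text{ for all }y\},\\
F'&:=\{w'\in V'\mid\ord_y(w'\alpha)-s_y>-1\text{ for all }y\}.
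\end{align*}
We call $s$ \emph{generic} if $\ord_yg+s_y\notin\BZ$ at every pole of $\alpha$. At any other point $y$ let $u_y$ be the formal primitive of $\alpha$ vanishing at $y$. The relation to be studied is that, for suitable constants $\delta_y$,
\begin{equation}\label{Star}
\sum_{y\text{ not a pole}}\Res_y\ (\delta_y+u_y)\,\partial^i(w)\,w'\alpha=0\qquad\text{for all }w\in F,\ w'\in F',\ i\ge0.
\end{equation}

As a differential module over $k(Y')$, the space $V$ has finite monodromy. So it is a direct sum of simple modules $W$, and the trace form gives a dual decomposition of $V'$ into modules $W'$. Put $h(W):=\dim F\cap W$ and $h'(W):=\dim F'\cap W'$. If $W$ has rank $d$ and local monodromies $\gamma_b$, put
$$\mu(W):=\sum_{b\text{ not a pole}}\bigl(d\cdot\ord_b\alpha'+\operatorname{rank}(\gamma_b-1)\bigr).$$
In the group case we call $W$ \emph{periodic} if it is isomorphic to a non-trivial translate of itself. Otherwise no $W$ is called periodic.

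\begin{Prop}\label{Pure}
If $s$ is generic and \eqref{Star} holds, then $h(W)+h'(W)=\mu(W)$. If moreover $W$ is not periodic, then $h(W)h'(W)=0$.
\end{Prop}

\begin{Proof}
At a point $y$ which is not a pole, the completion of $V$ consists of Puiseux series in $u=u_y$, and $\partial=d/du$. Let $\CM_y$ be the subspace of series with only non-integral exponents. Then $\CM:=\bigoplus\CM_y$ is a vector space over $\BK:=k((\partial^{-1}))$, with the monomials of exponent in $(-1,0)$ as a finite basis. Define $\CM'$ likewise from $V'$. The pairing $\sum\Res_y ww'\alpha$ is the residue of a perfect sesquilinear pairing over $\BK$.

The projectors onto the summands $W$ extend to the completions and commute with $\partial$ and with functions on $Y'$. So they preserve exponents, and they decompose $F$ and $\CM$. The part of $\CM$ belonging to $W$ has dimension $\mu(W)$.

Let $\hat F\subset\CM$ and $\hat F'\subset\CM'$ be the $\BK$-spans of the images of $F$ and $F'$. An element $w\in F$ has exponents $>-1$. If it has no negative exponent, then $\dv w+s\ge0$, with strict inequality at the poles of $\alpha$. As the degree is zero, and $V\neq k(Y)$ when there are no poles, this forces $w=0$. Hence $\dim_\BK\hat F=\dim F$, and likewise for $F'$. By Riemann--Roch, $\dim F+\dim F'\ge\dim_\BK\CM$.

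For $i\ge0$ the differential $\partial^i(w)w'\alpha$ is regular at the poles of $\alpha$, so $\partial^iw$ is orthogonal to $w'$ by the residue theorem. For $i<0$ this holds by the size of the exponents. Thus $\hat F$ and $\hat F'$ are orthogonal complements, which gives the first assertion.

In the same way \eqref{Star} holds for all $i\in\BZ$. Since $[\partial,\delta+u]=1$, it follows that $(\delta+u)\hat F$ is orthogonal to $\hat F'$. So $\hat F$ is stable under $\delta+u$. Consider the series with exponents $>-1$, modulo those with large exponents. There $u$ is the nilpotent part of $\delta+u$, and $\partial u$ is diagonal with eigenvalues that distinguish the exponents. As $\hat F$ is closed, it is therefore spanned by homogeneous elements. The same then holds for $\hat F'$.

Suppose that $0\ne w'\in F'\cap W'$. Choose a non-zero homogeneous component $(\lambda_yu^{-\beta})_y\in\hat F'$ of its image. For $w\in V$ put
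$$L(w):=\sum_y(1+\ord_y\alpha)\,\lambda_y\,w_y^{(\beta)}(u),$$
where $w_y^{(\beta)}$ is the part of the expansion at $y$ with exponents in $\beta+\BZ$. Orthogonality says that $L$ vanishes on $F$. It also vanishes on the summands other than $W$, but not on $V$. So it is non-zero on $W$.

By averaging over the branches of the Puiseux series, we can write $L$ as a linear combination of differential embeddings of $k(Y)(g)$ into the field of Puiseux series. Group the terms by their restrictions $\rho$ to $k(Y')$, so that $L=\sum L_\rho$. Each $L_\rho$ is $\rho$-linear and commutes with $\partial$. Hence it is zero or injective on $W$, and at least one is injective.

Now suppose that also $0\ne w\in F\cap W$. Then $\sum L_\rho(w)=0$. In the case of general type, $L_\rho(w)$ is algebraic over $\rho(k(Y'))$, so by Theorem \ref{Indep} every $L_\rho(w)$ is constant. Then $w$ is constant and has no negative exponent, a contradiction. In the group case the $\rho$ are distinct translates of the exponential map and have the same image. The non-zero $L_\rho(W)$ are simple modules over this image. If $W$ is not periodic they are pairwise non-isomorphic, so their sum is direct. This is again a contradiction.
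\end{Proof}

\section{Large abelian subgroups}\label{Abelian}

From now on we argue with sequences of covers and pass to subsequences freely. The words \emph{bounded} and \emph{large} refer to the sequence at hand.

\begin{Thm}\label{VirtAb}
Let $X_i$ be CM covers with $|G_i|\to\infty$, and let $A_i<G_i$ be abelian normal subgroups of bounded index. Then for all large $i$:
\begin{enumerate}
\item[(a)] The curve $X_i$ has genus $1$ or is dominated by a Fermat curve.
\item[(b)] The group $G_i$ is solvable and has an abelian subgroup of index at most $12$.
\item[(c)] If $A_i$ is elementary abelian of large exponent, its rank is at most $2$. If the rank is $2$, then $G_i$ acts on it with determinant $\pm1$.
\end{enumerate}
\end{Thm}

The proof occupies the rest of this section. It suffices to prove the assertions for a subsequence, so we may assume that the cover $Y=X_i/A_i$ is independent of $i$. Let $Y^\circ$ be the complement of its cusps and $J:=\Jac(Y)$.

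The character groups $\Lambda_i$ of the $A_i$ lie in the compact torus $\Hom(\pi_1(Y^\circ),\BR/\BZ)$. We may assume that they converge in the Hausdorff topology to a closed subgroup $\Lambda$. This group is infinite. It contains $\Lambda_i$ for large $i$, because the quotient torus has no small subgroups.

We may also assume that for every prime $p$ the $p$-parts of the $\Lambda_i$ converge to some $\Lambda^p$, and that the prime-to-$p$ parts $\Lambda_i^{p'}$ converge to some $\Lambda^{p'}$. Then $\Lambda^{p'}=\Lambda$ for large $p$. Indeed, the sum of the identity components of all $\Lambda^p$ is a finite sum. So for large $p$ the group $\Lambda/\Lambda^{p'}$ is a finite $p$-group, and it is a quotient of $\pi_0(\Lambda)$. We apply Proposition \ref{Relation} to the CM covers belonging to the $\Lambda_i^{p'}$.

\subsection*{From characteristic $p$ to characteristic $0$}

Let $g$ be an eigenfunction for some abelian cover of $Y^\circ$ of degree prime to $p$, and let $s$ be a real divisor. Suppose that a function $f$ on the reduction of $Y$, with $\alpha:=d\log f\ne0$, has the following properties:
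\begin{enumerate}
\item[(i)] The divisor $\dv g+(s+j\dv f)/p$ is admissible for all $j\in\BZ$.
\item[(ii)] Up to a rational function independent of $y$, the element $\xi_y(\alpha)$ is a regular function $\lambda_y$. This function is zero if $y$ is a pole of $\alpha$, and satisfies $d\lambda_y\equiv\alpha$ modulo $z^{p-1}dz$ otherwise.
\end{enumerate}

Write $w=\sum_{j=0}^{p-1}w_j^pf^j$. Then $\CC(f^{-j}w\alpha)=w_j\alpha$ and $\partial^iw=\sum j^iw_j^pf^j$. Apply \eqref{Adm} to $f^{-j}w\alpha$ and $f^jw'\alpha$, multiply by $j^i$, and sum over $j$. This gives $\sum\Res_y\lambda_y\,\partial^i(w)w'\alpha=0$. Multiplying $w$ and $w'$ by the horizontal functions $g^p$ and $g^{-p}$, we get the same equation for the spaces $F$ and $F'$ attached to $V=g^pk(Y)$ and $s$.

For fixed $i$ the poles have bounded order. So for large $p$ we may replace $\lambda_y$ by $\delta_y+u_y$, with a truncated primitive $u_y$. Suppose that (i) and (ii) hold for infinitely many $p$, with $V$ and $s$ fixed. Then \eqref{Star} holds over an ultraproduct of the fields $\bar\BF_p$, for the ultraproduct $\alpha$ of the differentials $d\log f$.

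\medskip
Let $U$ be the lattice of units of $Y^\circ$ modulo constants. Roots of units define the \emph{Kummer characters} $U\otimes\BQ/\BZ$. We distinguish two cases.

\subsection*{The exponent of $\Lambda_i$ modulo Kummer characters tends to infinity}

We show that $X_i$ has genus $1$ and is unramified over $Y$, which implies all three assertions. The hypothesis persists for $\Lambda_i^{p'}$, in the form that the exponent is unbounded, for all but at most one $p$. Take a large $p$ which splits completely in the center of $\End(J)\otimes\BQ$.

Let $K$ be a number field over which $Y$ and its cusps are defined, and let $\Gamma\subset J(K)$ be the cuspidal subgroup. For a character write $\dv g=M+\Delta_0$, where $M$ is integral of degree $0$ and $\Delta_0$ is supported at the cusps. For characters in $\Lambda_i^{p'}$, a multiple of $M$ by an integer prime to $p$ lies in $\Gamma$.

We claim that the reductions of the $K$-conjugates of these points $M$ form an infinite set. Otherwise they are killed by some $n$. Then $n(\sigma M-M)$ is a prime-to-$p$ torsion point with trivial reduction, for each $\sigma\in\Gal(\bar K/K)$. So $nM\in J(K)$. By the Mordell--Weil theorem a bounded multiple of $M$ lies in $\Gamma$. A bounded multiple of the character is then Kummer, contrary to the hypothesis.

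By the pigeonhole principle, for each $\epsilon>0$ infinitely many reductions $M$ already arise from conjugates of characters for which all coefficients of $\Delta_0$ lie in $(-\epsilon,\epsilon)$. For small $\epsilon$ these $M$ are admissible. Their Zariski closures stabilize, as $\epsilon\to0$, to an infinite closed set which is stable under multiplication by all integers. A component of maximal dimension which is periodic under multiplication by $2$ is a translate of an abelian subvariety $B\ne0$, by comparison of degrees. As all points over $\bar\BF_p$ are torsion, the closed set contains $B$ itself.

If $Y$ has genus $\ge2$, choose $g$ such that $\dv g$ is a point of order $2$ of $B$. If $Y$ has genus $1$ and the $X_i\to Y$ are ramified, fix a ramified character of finite order in $\Lambda$ and let $g$ be an eigenfunction for it. Its exponents are limits of exponents from $\Lambda_i^{p'}$. So $\dv g+M$ is admissible for infinitely many $M$, hence for all $M\in B=J$. In both cases $\dv g+M$ is admissible for all $M\in B[p]$.

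The reduction of $J$ is ordinary. So there is $M_1\in B$ of order $p$, say with $pM_1=\dv f$. Then (i) holds with $s=0$, and $\alpha=d\log f$ is holomorphic and non-zero. As $p$ splits completely, $\phi_1$ preserves the holomorphic differentials and is inverse to $\CC$ on them. Hence $\phi_1\alpha=\alpha$ in de Rham cohomology. On the level of cocycles this says that $\xi_y(\alpha)=\lambda_y-\lambda$ and $d\lambda_y=\alpha-\phi_y^*\alpha/p$, which is (ii).

There are only finitely many possibilities for $V$, so we obtain \eqref{Star} with $\alpha$ holomorphic. The curve $Y'$ has positive genus. If it is elliptic, choose it so that the number of summands $W$ with $\mu(W)>0$ is maximal. None of these is then periodic, since a periodic one becomes reducible on the quotient by the translation.

By the choice of $g$, some $W$ has $\mu(W)>0$. Thus either $Y'$ has genus $\ge2$ or $W$ is ramified. By the Chevalley--Weil formula both $h(W)$ and $h'(W)$ are positive, contradicting Proposition \ref{Pure}.

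\subsection*{The exponent of $\Lambda_i$ modulo Kummer characters is bounded}

Now the identity component of $\Lambda$ is $T\otimes\BR/\BZ$ for a saturated sublattice $0\ne T\subset U$. Let $Y_n\to Y$ be the abelian cover with character group $\Lambda[n]$. It is Galois over $\BP^1$, and each $X_i$ is a quotient of some $Y_n$. So it suffices to prove (a) and (b) for each $Y_n$, and to show that $T$ has rank at most $2$.

By approximation, $\dv g+s$ is admissible for large $p$, whenever $g$ belongs to a character in $\Lambda[n]$ and $s\in\dv(T\otimes\BR)$. So (i) holds for every $f\in T$. Choose $f$, depending on $p$, such that its coordinates in a basis of $T$ become linearly independent over $\BQ$ in the ultraproduct. Take $\phi(f)=f^p$, and at each zero or pole of $f$ take a parameter $z$ of which $f$ is a power. Then (ii) holds. Hence \eqref{Star} holds for every eigenspace $V\subset k(Y_n)$ and every $s$ in $\dv(T\otimes\BR)$.

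Comparison of residues shows that the divisors of the elements of $T$ are pullbacks from $Y'$. Taking norms, we see that $T\otimes\BQ$ comes from units on the complement of the poles of $\alpha'$. Each pole $b$ of $\alpha'$ thus gives a non-zero linear form $s\mapsto s'_b$ on $T\otimes\BR$.

A \emph{wall} of $W$ is a hyperplane on which $s'_b+a$ is a fixed integer, for some pole $b$ and some local exponent $a$ of $W$ at $b$. Its \emph{multiplicity} is the number of pairs $(b,a)$, counted with multiplicity, which define it.

\begin{Prop}\label{Walls}
If $W$ is not periodic and $\mu(W)>0$, then every wall of $W$ has multiplicity $\mu(W)$, and the linear forms defining it are positive multiples of each other.
\end{Prop}

\begin{Proof}
Take a general point $s_0$ of the wall. The spaces $F\cap W$ and $F'\cap W'$ at $s_0$ are the sections of two vector bundles on $Y'$; call their dimensions $h_0$ and $h_0'$. By Serre duality these bundles have no $H^1$, unless $W'$ has an element with divisor $s_0$ or $W$ one with divisor $-s_0$. In rank $\ge2$ this fails for general $s_0$, and in rank $1$ it would force $\mu(W)=0$.

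Split the multiplicity as $m_++m_-$ according to the sign of the linear form, with $m_+>0$. On the two sides of the wall the pair $(h,h')$ is $(h_0+m_+,h_0'+m_-)$ and $(h_0+m_-,h_0'+m_+)$. Proposition \ref{Pure} gives $h_0=h_0'=m_-=0$ and $m_+=\mu(W)$.
\end{Proof}

\Step{Rank at least $2$.}
The residues of $\alpha$ span a $\BQ$-vector space of dimension $\ge2$, so $(Y,\alpha)$ is of general type. Let $Y'$ have genus $g'$, and let $\alpha'$ have $m$ poles. Apply Proposition \ref{Walls} to the trivial module, which has $\mu=2g'-2+m>0$. The linear forms fall into classes of $\mu$ positive multiples of each other, and different classes are not proportional. As their sum is zero, there are at least three classes. So $m\ge3(2g'-2+m)$, which gives $g'=0$ and $m=3$. In particular $T$ has rank $2$.

Now any $W$ of rank $d$ has $\mu(W)\ge d$, with equality only if it is unramified outside the three poles. By Proposition \ref{Walls} we have equality, and the three local monodromies are scalar. Hence $d=1$. Thus $Y_n\to Y'$ is an abelian cover of $\BP^1$ with three branch points, and $Y_n$ is dominated by a Fermat curve.

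Moreover $k(Y_n)$ is generated by roots of elements of $T$. So the kernel of the map $\Gal(Y_n/\BP^1)\to\GL(T)$ is abelian. Finite subgroups of $\GL_2(\BZ)$ have order at most $12$, and (b) follows.

\Step{Rank $1$.}
Here we may take for $Y\to Y'$ any non-constant unit $f$ with class in $T\otimes\BQ$. We claim:
\begin{equation}\label{Hyper}
\text{A summand $W$ of $k(Y_n)$ over $k(f)$ which is not periodic has $\mu(W)\le1$.}
\end{equation}
Indeed, let $W$ have rank $d$ and $\mu=\sum\mu_b>0$, where $\mu_b=\operatorname{rank}(\gamma_b-1)$ for $b\in\BG_m$. By Scott's inequality \cite{Scott} for $\End(W)$, the codimensions of the centralizers of the local monodromies add up to at least $2d^2-2$. At $0$ and $\infty$ the codimension is $d^2-d\mu$ by Proposition \ref{Walls}. At $b$ it is at most $2d\mu_b-\mu_b^2-\mu_b$. So $\sum(\mu_b^2+\mu_b)\le2$, proving \eqref{Hyper}. Note that a module with exactly one branch point in $\BG_m$ is never periodic.

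We also use two remarks on a non-abelian finite group $H$. First, its irreducible representations of degree $>1$ are jointly faithful, as they are stable under twisting by linear characters. Second, suppose that $\gamma\ne1$ satisfies $\operatorname{rank}(\rho(\gamma)-1)\le1$ for all irreducible $\rho$. In the equation $\sum_\chi\chi(1)\chi(\gamma)=0$ the linear characters have non-negative sum, and the others satisfy $\operatorname{Re}\chi(\gamma)\ge\chi(1)-2\ge0$. So every non-linear $\rho$ has degree $2$, and $\rho(\gamma)$ has the eigenvalues $1$ and $-1$.

Let $H<\Gal(Y_n/\BP^1)$ be the subgroup of index $\le2$ acting trivially on $T$. If the index is $1$, then after permuting $0,1,\infty$ we can take $f=t$, or $f=t^a(1-t)^b$ with coprime $a,b>0$. If the index is $2$, then $Y_n/H$ is a line with four cusps. The anti-invariant unit $f$ can then be taken to be a coordinate in which the cusps are $0,\infty,\pm1$. We treat these three cases in turn, and find each time that $H$ has an abelian subgroup of index $\le2$.

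\Step{Case A: $Y_n$ is Galois over the $f$-line, with at most one branch point in $\BG_m$.}
In this paragraph $H$ denotes the Galois group over the $f$-line. Let $x,\gamma,y$ be its inertia generators, with $\gamma$ at the point in $\BG_m$. If $H$ is abelian, we are done. Otherwise the second remark applies to $\gamma$ by \eqref{Hyper}, and twisting by linear characters shows that $\gamma^2=1$.

There is no irreducible representation of degree $3$, so each non-linear $\rho$ has dihedral projective image. Hence $\rho(x^2)$ or $\rho(y^2)$ is scalar. If $\rho_1(x^2)$ and $\rho_2(y^2)$ were both non-scalar, the two adjoint representations would have no common constituent, and $\rho_1\otimes\rho_2$ would be irreducible of degree $4$. So we may assume that $y^2$ is central.

Then $x\cdot\gamma x\gamma=y^{-2}$ shows that $\langle x,\gamma x\gamma\rangle$ is abelian of index $2$. The quotient of $Y_n$ by this subgroup is a line, over which $Y_n$ has at most three branch points. Thus $Y_n$ is dominated by a Fermat curve.

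\Step{Case B: $f=t^a(1-t)^b$.}
We may assume that $H$ is not abelian. Put $m:=a+b$. Over $\BG_m$ the map $f$ has a single critical point, which is simple, and its monodromy group is $S_m$. So the curve $f(t)=f(t')$ has one component $R$ besides the diagonal. Over the $t$-line, the Galois closure of $f$ has group $S_{m-1}$, which is generated by inertia outside $0,1,\infty$. Hence every irreducible representation $\rho$ of $H$ stays irreducible on $R$, and $\dim\End(f_*\rho)\le2$.

By \eqref{Hyper} the module $f_*\rho$ has at least $\dim\rho$ summands. So for non-linear $\rho$ the two pullbacks to $R$ are isomorphic. By the first remark, the compositum of $Y_n$ with the Galois closure of $f$ is therefore Galois over the $f$-line. If $m=2$, we are in Case A.

If $m\ge3$, its group is an extension of $S_m$ by $H$, in which the stabilizer of $t$ is $H\times S_{m-1}$. Some inertia generator over the critical value lies in the factor $S_{m-1}$, so it centralizes $H$. So does the normal subgroup it generates, whose quotient is cyclic. Then $H$ is cyclic modulo its center, a contradiction.

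\Step{Case C: $f$ is a coordinate on $Y_n/H$, with cusps $0,\infty,\pm1$.}
Let $\gamma_\pm$ be the inertia generators at $\pm1$. By Case A we may assume that both are non-trivial. An irreducible $\rho$ with $\mu(\rho)\ge2$ is periodic, hence invariant under $f\mapsto-f$. It splits into two summands over $k(f^2)$. So by \eqref{Hyper} both $\rho(\gamma_\pm)-1$ have rank $1$.

If $H$ is not abelian, the second remark now shows that every non-linear $\rho$ has $\mu(\rho)=2$ and is thus invariant. By the first remark $Y_n$ is Galois over the $f^2$-line, and we are in Case A.

If $H$ is abelian, each character is trivial on one of $\gamma_+$, $\gamma_-$, $\gamma_+\gamma_-^{-1}$. So either $\gamma_+=\gamma_-$, or both have order $2$. For suitable $m$ the field $k(Y_n)$ then lies in $k(f^{1/m},(1-f^2)^{1/m})$ or in $k(f^{1/m},\sqrt{1+f},\sqrt{1-f})$. With $2f=z^2+z^{-2}$, the latter lies in a field generated by roots of $z^4$ and $1+z^4$. In both cases $Y_n$ is dominated by a Fermat curve. This finishes the proof of Theorem \ref{VirtAb}.\hfill$\square$

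\section{Non-abelian chief factors}\label{Simple}

\begin{Prop}\label{NonAb}
There are only finitely many CM covers whose group has a unique minimal normal subgroup, of the form $S^n$ with $S$ non-abelian simple.
\end{Prop}

\begin{Proof}
We have $G<\Aut(S)\wr S_n$. Let $\ell$ be the characteristic of $S$ if it is of Lie type, and $\ell=2$ otherwise. Let $P$ be a Sylow $\ell$-subgroup of $G$. An $\ell$-subgroup of $S_m$ or of $\GL_m(\bar\BF_\ell)$ has length at most $1+\log_2m$. By the classification it follows that $\len(P)=O(1+\log(n\,v(|S|)))$. So Corollary \ref{Crude}\,(a) bounds $n\,v(|S|)$.

In an infinite sequence, therefore, $n$ is bounded, $S$ is of Lie type of bounded rank over a field of bounded degree, and $\ell$ is large. Then $P<S^n$ has exponent $\ell$, and the Schur multiplier of $G$ has order prime to $\ell$. With $|P|=\ell^m$, Theorem \ref{HT} gives
$$m\le\dep(P)+\tfrac3{\ell-1}+v(e),\qquad v(e)\le1.$$
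For $m=3$ this contradicts Proposition \ref{Depth}. For $m\ge4$ it contradicts the bound $\dep(P)\le\lceil\frac m2\rceil\frac\ell{\ell-1}$. Thus $m\le2$, and if $m=2$, then $\ell\mid e$. So $S=\PSL_2(q)$ with $q^n\in\{\ell,\ell^2\}$.

Let $T_1,T_2<\PGL_2(q)$ be the tori of orders $q-1$ and $q+1$. Choose primes $r_j$ such that the $r_j$-part of $|T_j|$ is large. At least one of them is odd, and if $q=\ell^2$, we can take $r_1$ odd.

Proposition \ref{Tree} applies at every prime. The Schur multiplier of $G$ is a $2$-group of bounded order. So Theorem \ref{HT} and Proposition \ref{Tree}\,(a),(b) show that for $r=r_j$ and suitable $\iota$ the group $Q$ is large. We use such $\iota$. Recall that the normalizer of a large $r_j$-subgroup of $\PGL_2(q)$ lies, up to conjugation, in the dihedral normalizer of $T_j$.

\Step{The case $G<\PGL_2(q)$.}
At most one $\gamma_b$ is an involution, since $G$ is not dihedral. If $I<T_j$, then by (c) two of the $\gamma_b'$ are elements of $T_j$ of large order. Otherwise (c) forces $r_j$ to be odd, so $I$ is dihedral of order $2|Q|$. By (c) and (d), one $\gamma'_b$ is then an involution and another generates $Q$.

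As there are only three branch points, the second alternative must hold for both $j$. So the $\gamma_b$ are an involution and two elements of large odd order. Now take $r=2$. By (a) and (c) the group $I$ contains the involution and an element of large odd order in a torus. Having a normal Sylow $2$-subgroup, it is cyclic. Its quotient of order $2$ contradicts (c).

\Step{The remaining case.}
Now $G_1:=G\cap\PGL_2(q)^n$ has index $2$ in $G$, and some $\gamma_a$ has order divisible by $\ell$. Two of the $\gamma_b$ lie outside $G_1$. For $r=r_j$ we have $|\Sigma|\ge2$, so $I\not\subset G_1$. Hence $Q\cap G_1$ has large image in each factor, and $|I|$ divides $8|T_j|^2$.

Thus for both $j$ the set $\Sigma$ consists of the two points other than $a$. Their inertia generators therefore have $2$-power order. By (a), an odd $r_j$ does not divide $e$.

If $n=2$, take an odd $r=r_j$. The Sylow $r$-subgroup is $(\BZ/r^i\BZ)^2$ with $r^i$ large, and Theorem \ref{HT} gives $2i\le i+\frac4{r-1}$, a contradiction. If $q=\ell^2$, take $r=r_1$. Since $\ell\equiv\pm1$ modulo $|Q|$, the group $I$ acts on $Q$ through $\pm1$. So it has a quotient which is cyclic of order $r$ or dihedral of order $2r$. By (c) this quotient is dihedral and both $\gamma_b'$ are reflections in it. This contradicts (d).
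\end{Proof}

The groups $G$ are generated by two elements, so they have a bounded number of normal subgroups of any given index. Intersecting the centralizers of all non-abelian chief factors, we obtain:

\begin{Cor}\label{Solv}
The group of a CM cover has a solvable normal subgroup of bounded index.
\end{Cor}

\section{Abelian chief factors}

\begin{Prop}\label{Affine}
For CM covers with group $G=N\rtimes H$, where $N=\BF_r^n$ is a faithful irreducible $H$-module, the order of $H$ is bounded.
\end{Prop}

\begin{Proof}
Suppose that $|H|\to\infty$. A Sylow $r$-subgroup has length at most $2+\log_2n$. So $n$ is bounded by Corollary \ref{Crude}\,(a), and $r$ is large. By Corollary \ref{Solv} and Mal'cev's theorem on completely reducible solvable linear groups, $H$ has an abelian normal subgroup of bounded index. Hence $r\nmid|H|$.

The $r$-part of $H^2(G,\BC^\times)$ is the space of $H$-invariant alternating forms on $N$, which vanishes for odd $n$. Theorem \ref{HT} therefore gives $n\le2$. If $r\nmid e$, it gives $n=1$ or $H<\SL_2(\BF_r)$. Put $Y:=X/N$, and note that Proposition \ref{Tree} applies at every prime other than $r$.

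\Step{The case $r\mid e$.}
Some $\gamma_b$ has a non-zero power in $N$, so its image in $H$ fixes a non-zero vector. We claim that $Y\cong\BP^1$, and that $H$ has a cyclic subgroup $H_0$ of index $\le2$ acting freely on $N\smallsetminus\{0\}$. This is clear if the image is trivial.

Otherwise $n=2$ and the image is a pseudoreflection. Apply Proposition \ref{Tree} at a prime dividing its order. Then $I$ contains a non-zero $x\in N$. This element commutes with $Q$, because $[x,Q]\subset N\cap Q$, and it lies in a cyclic complement of $Q$. So the image of $I$ in $H$ fixes $x$ and is a cyclic group of pseudoreflections.

By (c), the group $H$ is thus generated by two pseudoreflections which have conjugate non-trivial powers. If its projective image were bounded, so would be their orders, hence $\det H$, and hence $H$. So the projective image is a large dihedral group. The two generators lie both inside or both outside its cyclic subgroup of index $2$, hence both outside. They are thus involutions, and $H$ is dihedral. The claim follows.

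Put $m:=|H_0|$. There are $m$ cusps of $Y$ whose inertia generators form a free $H_0$-orbit $O\subset N$. For $j$ prime to $r$, the mean of $|\sum_{x\in O}\chi^j(x)|^2$ over the characters $\chi$ of $N$ is $m$. Choose a prime $p\ge5$ not dividing $|G|$, with $p=O(\log m)$. By Weyl's criterion we can choose $\chi$ such that the exponents of $\chi$ and $\chi^p$ at these cusps become equidistributed. This contradicts Corollary \ref{Equi}.

\Step{The case $r\nmid e$.}
Now $X\to Y$ is \'etale and $H$ is cyclic or dicyclic. In the dicyclic case, two inertia generators have order $4$ and lie outside the cyclic subgroup of index $2$, and the third lies inside. Apply Proposition \ref{Tree} at the prime $2$. If the third has odd order, there is a quotient cover of genus $0$ with group $\BZ/4\BZ$. If it has even order, its odd part normalizes a $2$-group containing an element which inverts it. Then the odd part is trivial, and there is a quotient cover of genus $0$ whose group is a large dihedral $2$-group. Both are impossible, as $\PGL_2(\bar\BF_2)$ has no element of order $4$.

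So $H$ is cyclic, say of order $m$. With $q:=|N|$, either $q=r\equiv1$ modulo $m$, or $q=r^2$ and $r\equiv-1$ modulo $m$. Every character of $H$ occurs at most once in $H^1(Y)$. Over $\BW$ the $r$-divisible group of $\Jac(Y)$ thus decomposes into pieces of height $1$ in the first case, and into Lubin--Tate groups of height $2$ in the second. All its $r$-torsion is rational over $\BW[1/r][\lambda]$, where $\lambda^{q-1}=r$. The cover $X\to Y$ is the pullback of the isogeny which is multiplication by $r$ on one piece $\CG$ and an isomorphism on the others.

Choose a cusp $y$ of $Y$ with ramification index $e_1\ge\sqrt m$. Choose distinct primes $p,p'\ge5$ of size $O(\log m)$ not dividing $|G|$. By inclusion and exclusion, the number of $h\in(0,e_1)$ prime to $e_1$ with $p\mid h$ and $p'\mid e_1-h$ is $\phi(e_1)/pp'+O(2^{\omega(e_1)})$, which is positive. Fix such an $h$.

The holomorphic eigendifferentials of $Y$ are $t^{a-1}(1-t)^{b-1}dt$ with $a,b,a+b\in(0,1)$. We can prescribe $\iota$ on the roots of unity, and $\CG$ has dimension $1$ for at least one of $\iota$ and $\iota c$. So for suitable $\iota$ the cotangent space of $\CG$ is spanned by a differential whose order at $y$ is $h-1$ or $e_1-h-1$, also modulo $r$. By symmetry assume the former. Note that $r\nmid h$, because $p\mid h$ and $h\le r$.

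Choose a coordinate $w$ on $\CG$ with $[r](w)=rw+w^q$. In a suitable coordinate $x$, the Abel--Jacobi map from the residue disc of $y$ to $\CG$ is $x\mapsto x^h$. Over this disc, $X$ is therefore given by $rw+w^q=x^h$. The substitution $w=\lambda w_1$ and $x=\lambda^{q/h}x_1$ turns this into
$$w_1+w_1^q=x_1^h,$$
which gives a component of the stable reduction of $X$.

Take $\sigma$ of pro-order prime to $r$ in the absolute Galois group of $\BW[1/r][\lambda]$, such that $\sigma$ multiplies $\lambda^{1/h}$ by a primitive $h$-th root of unity. It acts trivially on $H_1(Y,\BF_r)$, hence on the pro-$r$ completion of $\pi_1(Y,y)$, and hence on the $r$-adic Tate module of $\Jac(X)$. So it fixes all endomorphisms of $\Jac(X)$.

The automorphism which $\sigma$ induces on the reduction of $\Jac(X)$ thus commutes with these endomorphisms. As a CM algebra is its own commutant, this automorphism lies in $Z$. By its action on the above component, it has a primitive $h$-th root of unity as an eigenvalue. So $Z$ is ramified at $p$, contradicting Corollary \ref{Crude}\,(b).
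\end{Proof}

\section{The Fitting subgroup}\label{Fitting}

We write $\Phi(P)$ for the Frattini subgroup of $P$ and $\Phi^n(P)$ for its iterates.

\begin{Prop}\label{LargeR}
Consider CM covers whose group has a normal $r$-subgroup $P$ of bounded index. If $r$ is large, then $P$ is abelian.
\end{Prop}

\begin{Proof}
Suppose not. By Theorem \ref{VirtAb}\,(c) for $G/\Phi(P)$, the space $V:=P/\Phi(P)$ has dimension $2$ and the determinant of the action is $\pm1$. Write $G=P\rtimes H$. Passing to a quotient, we may assume that the commutator subgroup $P'$ has order $r$ and that $H$ acts faithfully on $V$. Then $H$ acts on $P'$ by $\det V$.

We claim that $\det V$ is a constituent of $V$. If $P'\subset P^r$, this holds because the $r$-th power map is an equivariant homomorphism. Otherwise $P/P^r$ is the Heisenberg group of order $r^3$, whose Schur multiplier is $V\otimes\det V$. By Theorem \ref{HT} and Proposition \ref{Depth}\,(b), the Schur multiplier of $G/P^r$ has order divisible by $r$. So $V\otimes\det V$ has a trivial constituent, and the claim follows.

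Thus $V=1\oplus\det V$ and $|H|\le2$. So $X/P$ is a line, with three or four cusps. Some character of $V$ is ramified at exactly two of them: for $H=1$ that of $t^{1/r}$, and for $|H|=2$ an anti-invariant one. Its kernel $A<P$ is abelian, because $\Phi(P)$ is central, and $X/A\cong\BP^1$.

The cover $X/\Phi(P)\to X/P$ is ramified at a third cusp. The $r$ cusps of $X/A$ above it have inertia generators which form a coset of $P'$. Let $\chi$ be a character of $A$ which is non-trivial on $P'$. Then the exponents of $\chi$ at these cusps form a coset of $\frac1r\BZ/\BZ$, and so do those of $\chi^5$. This contradicts Corollary \ref{Equi} with $p=5$.
\end{Proof}

\begin{Prop}\label{SmallR}
Fix $r$, and consider CM covers whose group has a normal $r$-subgroup $P$ of bounded index. If $|G|$ is large, then $G$ has an abelian subgroup of index at most $12$.
\end{Prop}

\begin{Proof}
Take a sequence of counterexamples with $|G_i|\to\infty$. For each $n$ the order of $G_i/\Phi^n(P_i)$ is bounded, so we may assume that the corresponding cover is independent of $i\ge n$. In the limit we get an infinite profinite group $\Gamma$ with a finitely generated open normal pro-$r$ subgroup $P$. All finite quotients of $\Gamma$ belong to CM covers.

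We claim that some open subgroup of $\Gamma$ has infinite abelianization. Corollary \ref{Crude}\,(a) gives $v(|P/\Phi^n(P)|)\le5n+O(1)$. So $\Phi^n(P)$ is generated by five elements for infinitely many $n$. A sufficiently small open normal subgroup with a given number of generators is powerful \cite[Prop.\;3.9]{DDMS}. Hence $\Gamma$ has a uniform open normal subgroup $U$, say of dimension $d$.

Put $U_n:=U^{r^n}$ and apply Theorem \ref{HT} to $\Gamma/U_n$. The groups $U_j/U_{2j}$ are abelian of exponent $r^j$, so $\dep(U/U_n)\le n+O(\log n)$. Also $v(e)\le n+O(1)$. Therefore
$$dn\ \le\ 2n+v\bigl(\exp H_2(U/U_n,\BZ)\bigr)+O(\log n).$$
By Lubotzky and Mann \cite{LM}, the exponent of the Schur multiplier of a finite powerful group divides the exponent of the group. Hence $d\le3$.

If the claim fails, the Lie algebra of $U$ is perfect, and so it is simple of dimension $3$. Then $H_2(U,\BZ_r)$ is finite by Lazard's comparison with Lie algebra homology, and $U_n/[U,U_n]$ has bounded order. By the five term exact sequence $H_2(U/U_n,\BZ)$ has bounded order. The inequality now gives $d\le2$, a contradiction. This proves the claim.

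For large $n$ the group $\Gamma/\Phi^n(P)$ is therefore a quotient of arbitrarily large finite quotients of $\Gamma$, with abelian kernel. By Theorem \ref{VirtAb}\,(b) it has an abelian subgroup of index $\le12$.

Refine the series $\Phi^n(P_i)$ to a chief series of $G_i$, and let $G_i'$ be the first quotient without such a subgroup. Then $|G'_i|\to\infty$. The last chief factor $N_i<G_i'$ is centralized by $P_i$, so it has bounded order, and $G'_i/N_i$ has an abelian subgroup of index $\le12$. Thus $G_i'$ has a subgroup of bounded index whose commutator subgroup is central and of bounded order. This subgroup has a bounded number of generators, so its center has bounded index. Now Theorem \ref{VirtAb}\,(b) applies to the $G_i'$ and gives a contradiction.
\end{Proof}

\noindent{\bf Proof of Theorem \ref{Main}.}\
The jacobians of Fermat curves have CM, so (b) implies (a).

Now let $X$ be any CM cover. By Gasch\"utz's theorem, the Fitting subgroup of $G$ is the intersection of the centralizers of the chief factors which are non-abelian or complemented. For a non-abelian factor $N$, Proposition \ref{NonAb} applies to $G/C_G(N)$. For a complemented abelian factor $N$, the group $N\rtimes(G/C_G(N))$ is a quotient of $G$, and Proposition \ref{Affine} applies. Since $G$ has two generators, its Fitting subgroup has bounded index.

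Each Sylow subgroup of the Fitting subgroup maps isomorphically to a normal subgroup of bounded index in a quotient of $G$. By Proposition \ref{LargeR} it is abelian unless its prime is bounded. By Proposition \ref{SmallR} it has in any case an abelian subgroup of bounded index. Hence $G$ has an abelian normal subgroup whose index is bounded by an absolute constant.

There are only finitely many covers of any given degree. So Theorem \ref{VirtAb} applies to every infinite sequence of distinct CM covers. Taking the covers $X\to X/\Aut(X)$ for the curves with many automorphisms and CM jacobian, we obtain the theorem.\hfill$\square$

\end{document}
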